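\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{parameter}[thm]{Parameter}

\newcommand{\T}{\mathsf{T}}
\newcommand{\Syn}{\mathsf{Syn}}
\newcommand{\ISyn}{\mathsf{ISyn}}
\newcommand{\Kan}{\mathsf{Kan}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Ty}{\mathsf{Ty}}
\newcommand{\Tm}{\mathsf{Tm}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Lift}{\mathsf{Lift}}
\newcommand{\Ext}{\mathsf{Ext}}
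\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Elim}{\mathsf{Elim}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\con}{\mathsf{con}}
\newcommand{\node}{\mathsf{node}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\WP}{\mathsf{WP}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ext}{\triangleright}
\newcommand{\emp}{{\diamond}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\quo}[1]{\ulcorner #1\urcorner}

\title{Classical Homotopy Type Theory Eats Itself\\ and Is Complete for Simplicial Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shulman asked in 2014 whether homotopy type theory (HoTT) can interpret its own syntax in a univalent universe. The syntax is a set and the universe is not truncated, so recursion on the syntax does not apply. We answer the question for \emph{classical HoTT}, which is HoTT with choice for set-indexed families of types and Whitehead's principle. For every $n$, this theory defines an interpreter for its own fragment with $n$ univalent universes, inductive types and pushouts. It also proves, for each type of the fragment, that the interpretation of its quotation is equivalent to the type itself.

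It follows that the two axioms are complete for Voevodsky's simplicial model: a proposition is provable in classical HoTT if and only if ZFC proves that it holds in this model. In particular, two-level type theory over classical HoTT proves no new propositions.
\end{abstract}

\section{Introduction}

The intrinsic syntax of a type theory is its initial category with families (CwF), with all sorts truncated to sets \cite{AK16}. In the \emph{standard interpretation}, a context denotes a type, a type denotes a family of types, and every type former denotes the corresponding type former of the ambient theory. Under uniqueness of identity proofs this is a definition by recursion. In HoTT it is not, because a univalent universe is not a set.

Altenkirch, Kaposi and Xie \cite{AKX} gain one dimension. For a theory with $\Pi$-types and a base family, they show that a groupoid-truncated syntax with finitely many coherence laws is still a set. The syntax can therefore be interpreted in the groupoid of sets. The underlying question is Shulman's \cite{eat}: can HoTT interpret its own syntax, universes included, in arbitrary types? A direct recursion needs infinitely many coherence laws, and no way of listing them inside HoTT is known.

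We take a different route, which is available under two axioms: choice for set-indexed families of types, and Whitehead's principle. Both are propositions of ordinary HoTT, and both hold in the simplicial model. We call the resulting theory \emph{classical HoTT}. Its sets form a model of ZFC, so the syntax can be interpreted in simplicial sets with no coherence problem. We then turn each simplicial set into a type. Our main results say that this composite is the standard interpretation, and draw the logical consequence.

\begin{quote}
\textbf{For every $n$, classical HoTT defines an interpreter $\sem{-}$ for its own fragment with $n$ universes, and constructs an equivalence $\sem{\quo{A}}\simeq A$ for every closed type $A$ of that fragment.}

\textbf{A proposition is provable in classical HoTT if and only if ZFC proves that it holds in the simplicial model.}
\end{quote}

The bound $n$ is needed by G\"odel's second incompleteness theorem. The second statement identifies what HoTT lacks as a theory of classical homotopy types. Any theorem about Kan complexes that can be stated in the language of HoTT follows from the two axioms, whichever methods of ZFC were used to prove it. We make no claim about self-interpretation without these axioms.

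\subparagraph*{Contributions.}
\begin{itemize}
\item We construct a self-interpreter with values in untruncated types (Problem~\ref{prob:interp}) and prove it adequate (Theorem~\ref{thm:adequacy}).
\item We prove completeness for the simplicial model (Theorem~\ref{thm:complete}).
\item Both results rest on a uniqueness theorem: two interpretations of the syntax in an $\infty$-category agree if they preserve finite limits, dependent products and universes (Theorem~\ref{thm:unique}). It covers inductive types and pushouts with definitional computation rules, and its proof uses no normalisation.
\item We deduce that every computable sequence of types of bounded universe level is an internal family, and that two-level type theory is conservative for propositions (Corollaries~\ref{cor:towers} and~\ref{cor:2ltt}).
\end{itemize}

\subparagraph*{Structure of the paper.}
Section~\ref{sec:meta} fixes the theory and the results we quote. Section~\ref{sec:syntax} interprets the syntax in simplicial sets, and Section~\ref{sec:real} realises simplicial sets as types. Section~\ref{sec:unique} proves the uniqueness theorem. Section~\ref{sec:results} combines the three, and Section~\ref{sec:conclusion} concludes.

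\subparagraph*{Related work.}
Shulman \cite{eat} observed that self-interpretation would yield semisimplicial types, whose definability in HoTT is still listed as open in \cite{Alt26}. Buchholtz \cite{Buchholtz} surveys these problems. Kraus \cite{Kraus} defines $\infty$-CwFs in two-level type theory \cite{2LTT}, which has a second, strict equality. Chen \cite{Chen} studies internal models with coherence up to dimension two. We know of no earlier self-interpreter for univalent universes in a theory obtained from HoTT by adding only propositional axioms.

Coherence in all dimensions has been studied externally. Uemura \cite{Uemura} approaches it by normalisation for $\infty$-type theories. Maruyama \cite{Maruyama} and Petrowitsch \cite{Petrowitsch} prove versions of the internal language conjecture. For theories with $\Sigma$, $\Pi$, identity types and universes, their results are stronger than our Theorem~\ref{thm:unique}. Their theories do not have natural numbers, $\W$-types or pushouts, which we need, and they do not give an interpreter inside type theory. Our proof is a gluing argument \cite{KHS} with relations that present equivalences, as in univalent parametricity \cite{TTS}. The use of partial elements to obtain strict computation rules comes from cubical models \cite{OP,CHM}.

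Our realisation follows the idea of Kan and Thurston \cite{KT,BDH} of replacing simplices by acyclic groups. Buchholtz, de Jong and Rijke \cite{BJR} develop acyclic types in HoTT and suggest a type-theoretic Kan--Thurston theorem as future work. We rely on W\"arn's theorem on pushouts of $1$-types \cite{Warn}. The simplicial model is due to Voevodsky \cite{KL}.

\section{Metatheory and notation}\label{sec:meta}

Statements about provability are proved in ZFC with infinitely many inaccessible cardinals. Nothing in this paper has been machine-checked. We use the notation of \cite{AKX}: $(x:A)\to B$ and $(x:A)\times B$ for dependent functions and pairs, $=$ for identity types and $\equiv$ for strict equality. A CwF has sorts $\Con$, $\Sub$, $\Ty$, $\Tm$, an empty context $\emp$, and context extension $\Gamma\ext A$ with projections $\p$, $\q$, lifted substitutions $\gamma^+$ and single substitutions $\langle a\rangle$. As in \cite{AKX}, a statement that asks for data is called a problem, and its proof a construction.

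\begin{defn}[Classical HoTT]\label{def:theory}
The theory $\T$ is that of a CwF with a presheaf $\Ty_i$ for each external level $i$ and the following structure.
\begin{itemize}
\item Every level has $\top$, $\Sigma$ and $\Pi$, with definitional $\beta$ and $\eta$ laws.
\item Every level has identity types, $\bot$, $\Nat$, $\W$-types and pushouts. They eliminate into every level. Computation is definitional on point constructors and propositional on the path constructor of a pushout.
\item There are types $\U_i:\Ty_{i+1}\,\Gamma$ with natural bijections $\El:\Tm\,\Gamma\,\U_i\cong\Ty_i\,\Gamma$, and natural maps $\Lift:\Ty_i\,\Gamma\to\Ty_{i+1}\,\Gamma$ with $\Tm\,\Gamma\,(\Lift\,A)\cong\Tm\,\Gamma\,A$.
\item For each universe there are four axioms: function extensionality, univalence, and
\begin{align*}
\AC&:(X:\U_i)\to\mathsf{isSet}\,X\to(Y:X\to\U_i)\to\big((x:X)\to\|Y\,x\|\big)\to\|(x:X)\to Y\,x\|,\\
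\WP&:(X:\U_i)\to\big((k:\Nat)\to X\text{ is $k$-connected}\big)\to\mathsf{isContr}\,X.
\end{align*}
\end{itemize}
The fragment $\T_n$ has the levels $0,\dots,n$, the universes $\U_0,\dots,\U_{n-1}$, and the axioms that can be stated with them.
\end{defn}

Sums, sequential colimits, truncations and quotients are definable from pushouts \cite{Rijke}. The axiom $\AC$ is $\mathsf{AC}_{\infty,-1}$ of \cite[Exercise 7.8]{Book}. Its family $Y$ need not consist of sets.

\begin{lemm}\label{lem:choice}
The theory $\T$ proves excluded middle and the following.
\begin{enumerate}
\item Every type in $\U_i$ merely admits a surjection from a set in $\U_i$.
\item (Dependent choice.) If $X_0\leftarrow X_1\leftarrow\cdots$ are surjections and $X_0$ is merely inhabited, then so is the limit.
\item The cumulative hierarchy $V_i$ built from $\U_i$ is a model of ZFC, and every set in $\U_i$ is merely in bijection with one of its elements. For $i<j$, $V_i$ is the set of sets of rank below an inaccessible cardinal $\kappa_i$ of $V_j$.
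\end{enumerate}
\end{lemm}
\begin{proof}
Excluded middle follows from choice \cite[Section 10.1]{Book}. For (1), $\AC$ gives a section of $X\to\|X\|_0$, and any section is surjective. For (2), dependent choice for sets gives a compatible sequence of components. Use $\AC$ to choose a point in each, and again to choose the connecting paths.

For (3), $V_i$ is definable from $\W$-types and quotients \cite{Gylterud} and models ZFC \cite[Section 10.5]{Book}. The bijections come from the well-ordering theorem. Inside $V_j$, the set $V_i$ is transitive, contains $\omega$, and is closed under pairs, power sets and unions indexed by its elements. So it is a Grothendieck universe.
\end{proof}

We use three facts about $\infty$-categories. They concern $\pi$-tribes, the categories with fibrations that model $\Sigma$, $\Pi$ and identity types with function extensionality. Examples are the contexts of $\T$ and the Kan complexes. See \cite{Kapulkin} and \cite[Section 2]{Petrowitsch} for the first two facts, and \cite[Sections 7.5--7.6]{Cisinski} for the third.
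\begin{description}
\item[(F1)] The localisation of a $\pi$-tribe at its homotopy equivalences is locally cartesian closed. Its homotopy category consists of maps modulo homotopy. Localisation preserves the terminal object, pullbacks and dependent products of fibrations, and univalence. It sends type-theoretic pushouts to pushouts.
\item[(F2)] A univalent morphism is terminal in the $\infty$-category of its pullbacks and pullback squares. In particular, the class of its pullbacks determines it up to equivalence.
\item[(F3)] Consider a functor from a $\pi$-tribe to an $\infty$-category with finite limits which inverts homotopy equivalences and preserves the terminal object and pullbacks of fibrations. If it induces an equivalence of homotopy categories, then it induces an equivalence from the localisation.
\end{description}

\section{The syntax and its simplicial interpretation}\label{sec:syntax}

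\begin{defn}[Set-syntax]
Each $\T_n$ is a finitary generalised algebraic theory. It has an initial model $\Syn_n$, consisting of derivable expressions modulo derivable equality \cite{Cartmell}. The same construction in the sets of $\T$ gives the \emph{set-syntax} of $\T_n$, whose sorts are sets of $\T$. An element $x$ of $\Syn_n$ determines a closed term $\quo{x}$ of the set-syntax, its \emph{quotation}, uniquely up to provable equality.
\end{defn}

The set-syntax has the universal property of the quotient inductive-inductive type with the same signature, so it does not matter which of the two is used.

From now on, \emph{inductive type} means $\bot$, $\Nat$, a $\W$-type or a pushout. Each comes with two auxiliary types, in the context of its parameters.
\begin{itemize}
\item $\Ind$ is the type of triples consisting of $I:\U_i$, constructors on $I$, and a proof that this algebra is homotopy-initial among algebras in $\U_i$.
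\item Given a motive and methods, $\Elim$ is the type of sections of the motive together with a propositional computation rule for each constructor. The rule for the path constructor is stated with transports along the rules for the point constructors. When those are $\refl$, it is the primitive rule of $\T$.
\end{itemize}
The theory $\T$ proves that $\Ind$ and $\Elim$ are contractible \cite{AGS,Sojakova}. It also proves that the types of its axioms are propositions.

\begin{parameter}\label{par:N}
We fix $n$, and any $N>n$ such that $\T_N$ proves the finitely many instances of these facts that belong to the type formers and axioms of $\T_n$. Inside $\T$ we do set theory in $V:\equiv V_{N+1}$, which has inaccessibles $\kappa_0<\dots<\kappa_N$.
\end{parameter}

\subsection{Strict computation rules}

The next lemma is used here and in Section~\ref{sec:unique}. Let $\E$ be the category of simplicial presheaves on a small simplicial category, with the injective model structure. Simplicial sets are a special case. It is a presheaf topos whose cofibrations are the monomorphisms. Given $N+1$ sufficiently large inaccessibles, it has fibrant univalent universes $\UU_0,\dots,\UU_N$. They classify the fibrations with fibres smaller than these cardinals and are closed under $\Sigma$, $\Pi$ and identity types \cite{Shulman}. We use the extensional internal language of $\E$, with $\equiv$ for its equality and $\Omega$ for its type of propositions.

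An \emph{extension structure} on $X$ assigns to each $\varphi:\Omega$ and $u:\varphi\to X$ an element of $X$ that is strictly equal to $u$ when $\varphi$ holds. Write $\Ext\,X$ for the type of these. A family has an extension structure $e$ exactly when it is a trivial fibration. Then $\Ext\,X$ is also a trivial fibration: a partial element $e'$ defined on $\psi$ extends to $(\varphi,u)\mapsto e(\varphi\vee\psi,\,u\cup e'(\varphi,u))$. So there exists
\[
\varepsilon:(X:\UU_N)\to\mathsf{isContr}\,X\to\Ext\,X .
\]

A \emph{signature} consists of fibrant types of indices $I$, shapes $S$ and positions $D\,s$, with output indices $o\,s:I$ and input indices $t\,s\,d:I$. An \emph{algebra} is a fibrant family $X$ over $I$ with
\[
\con:(s:S)\to\big((d:D\,s)\to X\,(t\,s\,d)\big)\to X\,(o\,s).
\]
A \emph{displayed algebra} over it is a family $P$ of types in $\UU_N$ over $X$ with a method $m\,s\,g:((d:D\,s)\to P\,(g\,d))\to P\,(\con\,s\,g)$. A \emph{weak section} is a section $f$ of $P$ with paths $\beta:f\,(\con\,s\,g)=m\,s\,g\,(f\circ g)$. It is \emph{strict} if these equations hold strictly and $\beta$ is $\refl$.

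\begin{lemm}\label{lem:strict}
For a signature and an algebra $X$ in $\UU_l$, there is an algebra $\hat X$ in $\UU_l$ with a fibrewise equivalence $\hat X\to X$ that commutes strictly with $\con$. Every weak section of a displayed algebra over $\hat X$ is connected to a strict one by a path in the type of weak sections. Given $\varepsilon$, these constructions are terms of the internal language.
\end{lemm}
\begin{proof}
Define a family $Z\,i\,x$, for $i:I$ and $x:X\,i$, as an indexed $\W$-type in the topos. Its elements are $\node\,\varphi\,u$, where $\varphi:\Omega$ and $u$ gives, when $\varphi$ holds, a triple
\[
s:S,\qquad g:(d:D\,s)\to X\,(t\,s\,d),\qquad z:(d:D\,s)\to Z\,(t\,s\,d)\,(g\,d)
\]
with $(o\,s,\con\,s\,g)\equiv(i,x)$. Thus $Z\,i\,x$ is the type of partial elements of another type. It has an extension structure, given by flattening a partial partial element. So $Z$ is a trivial fibration, and its fibres are small enough for $\UU_l$. Put
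\[
\hat X\,i:\equiv(x:X\,i)\times Z\,i\,x,\qquad
\widehat{\con}\,s\,(g,z):\equiv\big(\con\,s\,g,\ \node\,\top\,(s,g,z)\big).
\]
The first projection is the required equivalence.

Let $(f,\beta)$ be a weak section of $(P,m)$. The types $P'\,y:\equiv(v:P\,y)\times(v=f\,y)$ are contractible, and they form a displayed algebra with
\[
m'\,s\,\hat g\,(v,h):\equiv\big(m\,s\,\hat g\,v,\ \mathsf{ap}\,(m\,s\,\hat g)\,(\mathsf{funext}\,h)\cdot\beta^{-1}\big).
\]
Define $f'\,y:P'\,y$ for $y\equiv(x,\node\,\varphi\,u)$ by recursion on $Z$. When $\varphi$ holds, $y\equiv\widehat{\con}\,s\,\hat g$ for the $s$ and $\hat g\equiv(g,z)$ given by $u$. Hence $m'\,s\,\hat g\,(f'\circ\hat g)$ is a partial element of $P'\,y$. Let $f'\,y$ be its extension by $\varepsilon$. Then $f'$ commutes strictly with the constructor. Its first component is a strict section of $P$. Its second component is a homotopy to $f$, and the equation this homotopy satisfies on constructors makes it a path of weak sections.
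\end{proof}

\subsection{A simplicial model without choices}

The usual construction of the simplicial model chooses some liftings. Inside $\T$ this would give only the mere existence of a model, whereas we need a term. We therefore work over the space of all choices.

\begin{problem}[Simplicial interpretation]\label{prob:sset}
In ZFC, from inaccessibles $\kappa_0<\dots<\kappa_N$ and no other parameters, define a contractible Kan complex $C$ and a model of $\T_N$ in simplicial sets over $C$. Its types of level $i$ should be the $\kappa_i$-small Kan fibrations, with dependent products as $\Pi$-types and path objects as identity types.
\end{problem}
\begin{proof}[Construction]
Let $\VV_i$ be the Hofmann--Streicher universe, whose $m$-simplices are the presheaves on $\Delta/[m]$ with values of rank below $\kappa_i$. The extensional type formers act on it by explicit formulas. Let $\UU_i\subseteq\VV_i$ consist of the simplices that present Kan fibrations. It is a Kan complex, it is univalent, and it is closed under $\top$, $\Sigma$, $\Pi$, path types, $\bot$, the discrete $\Nat$, and $\W$ \cite{KL,Streicher,BM}. A type of level $i$ over $\Gamma$ is a map $\Gamma\to\UU_i$, and a term is a section.

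Each remaining piece of structure will be a section of a trivial fibration $E\to B$, where $B$ is an object of parameters over $C$. We start with $C=\Delta^0$. When such a section is needed, we replace $C$ by the dependent product of $E$ along $B\to C$ and use the generic section. Dependent products preserve trivial fibrations, so $C$ remains a contractible Kan complex. Recall that a Kan fibration is trivial if its fibres over vertices are contractible. In particular, a family of propositions is trivial if those fibres are nonempty. There are finitely many steps.
\begin{enumerate}
\item The eliminator of path types. The sections of a motive that strictly extend a given method form a trivial fibration over the parameters, because $\refl$ is a trivial cofibration after every base change.
\item Witnesses of function extensionality and univalence, and the operator $\varepsilon$.
\item Pushouts. Over a span in $\UU_i$, consider the cocones in $\UU_i$ that have the dependent universal property for families in $\UU_N$. They form a proposition by univalence. At a vertex, a fibrant replacement of the double mapping cylinder is such a cocone. This gives pushouts with propositional computation rules. Apply Lemma~\ref{lem:strict} to the two point constructors. The path constructor and the universal property transport along $\hat X\simeq X$. The computation rule for the path constructor transports along the path of weak sections.
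\item $\AC$. At a vertex of the parameters we have a Kan complex $X$ with contractible components and a Kan fibration over it with nonempty fibres. Choose a vertex in each component and a vertex over it. This partial section extends along the trivial cofibration $\pi_0X\to X$.
\item $\WP$. At a vertex this says that a nonempty connected Kan complex with trivial homotopy groups is contractible.\qedhere
\end{enumerate}
\end{proof}

We write $\sigma$ for the resulting interpretation of the syntax of $\T_N$. Thus $\sigma\emp=C$, and every $\sigma\Gamma$ is a Kan complex. Over any vertex of $C$ we get Voevodsky's model, extended with pushouts. Carried out in $V$, the construction makes $\sigma$ a closed term of $\T$, defined on the set-syntax.

\section{Realising simplicial sets as types}\label{sec:real}

In this section we work in $\T$, except in Construction~\ref{con:external}. Groups, groupoids and simplicial sets belong to $V$. In particular a groupoid has a set of objects, and colimits of groupoids are strict.

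\subsection{Realisation}

A groupoid $G$ has a classifying $1$-type $\B G$, its Rezk completion \cite[Section 9.9]{Book}. The operation $\B$ is a pseudofunctor that sends $2$-categorical colimits to colimits of $1$-types. A functor is faithful exactly when its image under $\B$ is a $0$-truncated map. An \emph{embedding} of groupoids is a faithful functor that is injective on objects. A group is \emph{acyclic} if its integral homology vanishes in positive degrees.

\begin{lemm}\label{lem:groupoids}\leavevmode
\begin{enumerate}
\item $\B$ preserves coproducts and unions of sequences of embeddings.
\item $\B$ sends the pushout of an embedding and a faithful functor to a pushout of types. Both coprojections are faithful.
\item If $A$ is an acyclic group, then the suspension of $\B A$ is contractible.
\end{enumerate}
\end{lemm}
\begin{proof}
Pushouts and sequential colimits along functors that are injective on objects are $2$-categorical colimits. So in (1) and (2), $\B$ gives the $1$-truncation of the colimit of types. Set-indexed sums and sequential colimits of $1$-types are $1$-types \cite{SDR}, which proves (1). W\"arn \cite{Warn} proves that the pushout of a span of $0$-truncated maps between $1$-types is a $1$-type and has $0$-truncated coprojections. This proves (2).

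For (3), regard an $A$-module $M$ as a family over $\B A$, and put
\[
H^k(M):\equiv\|(x:\B A)\to K(M_x,k)\|_0 .
\]
The fibre sequences of Eilenberg--Mac Lane types make this a $\delta$-functor, and $H^0$ is the functor of invariants. Every module embeds in a coinduced one, which has the form $M_x\equiv(\mathsf{pt}=x)\to M'$. For such $M$, $\AC$ gives $K(M_x,k)\simeq((\mathsf{pt}=x)\to K(M',k))$. Hence $H^k(M)\cong\|K(M',k)\|_0$, which vanishes for $k>0$. So $H^*$ is effaceable, and it agrees with group cohomology. By acyclicity, $H^k(M)=0$ for constant $M$ and $k>0$.

The suspension $Y$ of $\B A$ is $1$-connected. Suppose it is $k$-connected, with $k\ge1$. Then $\|Y\|_{k+1}$ is $K(M,k+1)$ for an abelian group $M$. The truncation map represents a class in $H^{k+1}(Y;M)\cong H^k(M)=0$. So it is merely constant, and $M=0$. By induction and $\WP$, $Y$ is contractible.
\end{proof}

We will realise a simplicial set as a pushout of three $1$-types. Such a construction is coherent in every external dimension, for the following reason.

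\begin{construction}[External functors]\label{con:external}
Let $\Theta$ be a context of $\T$. Let $\C(\Theta)$ be the localisation of the $\pi$-tribe of telescopes over $\Theta$ with entries of level at most $N+1$. Let $D$ be a category defined in $\T$ whose objects form a set. Its objects and morphisms in context $\Theta$, modulo provable equality, form an ordinary category $D(\Theta)$.

A functor from $D$ to spans of groupoids gives a functor of $\infty$-categories $D(\Theta)\to\C(\Theta)$, by applying $\B$ and taking pushouts. Indeed, the $1$-types span a $(2,1)$-category in $\C(\Theta)$, so a pseudofunctor into them needs no further coherence. Taking pushouts is a functor by (F1). These functors commute with substitution in $\Theta$.
\end{construction}

Each step of the internal inductions below involves a diagram of fixed shape in a fixed context. Construction~\ref{con:external} supplies its commutativity data.

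\begin{problem}[Realisation]\label{prob:real}
Construct a functor $\R$ from simplicial sets to $\U_{N+1}$, of the form just described, such that each $\R\Delta^m$ is contractible and $\R$ preserves coproducts, pushouts along monomorphisms and unions of increasing sequences.
\end{problem}
\begin{proof}[Construction]
Call a presheaf on the poset of nonempty finite sets $S\subseteq\Nat$ a \emph{complex}. Its elements over $S$ are \emph{cells of size $|S|$}. Write $S$ also for the representable presheaf and $\partial S$ for the union of its proper faces. Both are subterminal, so every map out of them is a monomorphism. Every monomorphism of complexes is the union of a sequence whose $d$-th step is a pushout of a coproduct of maps $\partial S\to S$ with $|S|=d$. We call such a step a \emph{cell attachment}.

There is an explicit functorial embedding of every group into an acyclic group \cite{KT,BDH}. Also, every groupoid maps faithfully to the group obtained by identifying all its objects. This is Lemma~\ref{lem:groupoids}(2) for the span from its discrete set of objects to itself and to the point. Together these give an explicit faithful functor from any groupoid $H$ to an acyclic group $A(H)$.

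Define groupoids $G(S)$ by recursion on $|S|$, and extend $G$ to complexes by colimits. Once $G(\partial S)$ is defined, let $G(S)$ have object set $S$ and every hom-set equal to $A(G(\partial S))$. The faithful functor above gives an embedding $G(\partial S)\to G(S)$, which makes $G$ functorial in $S$.

We claim that $G$ sends monomorphisms to embeddings. Assume this for complexes with cells of size below $d$. Let $X$ have cells of size at most $d$, and let $X'$ consist of the cells of size below $d$. The attaching maps $\partial S\to X'$ go to faithful functors, so $G(X')\to G(X)$ is an embedding by Lemma~\ref{lem:groupoids}(2). Every map $\partial S\to X$ with $|S|\le d$ factors through $X'$, and so it too goes to a faithful functor. Lemma~\ref{lem:groupoids}(2) therefore applies to all cell attachments between such complexes, which proves the claim for $d$. Taking unions proves it in general. It follows that $\B G$ sends all cell attachments to pushouts. By Lemma~\ref{lem:groupoids}(1) and pasting, it preserves the three kinds of colimit in the statement.

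Let $r(X)$ be the pushout of
\[
\B G(X)\longleftarrow\sum_{S}X(S)\times\B G(S)\longrightarrow\sum_{S}X(S).
\]
This is $\B$ applied to a span of groupoids that is functorial in $X$. All three terms preserve the three kinds of colimit, hence so does $r$. The type $r(S)$ is contractible. Indeed, the summand for $S$ collapses $\B G(S)$ to a point. Each other summand then attaches the suspension of some $\B G(S')$, which is contractible by Lemma~\ref{lem:groupoids}(3).

More generally, $r$ sends the cone on a finite simplicial complex to a contractible type, by induction on the number of simplices of the base. Adding a simplex $S$ to the base attaches the cone on $S$, which is representable, along the cone on $\partial S$, to which the induction hypothesis applies.

Finally, as in Segal's construction \cite{Segal}, a simplicial set $K$ gives a complex $uK$ with $uK(S):\equiv K_{|S|-1}$, using the order of $S$. The functor $u$ preserves colimits and monomorphisms. Put $\R K:\equiv r(uK)$. The complex $u\Delta^m$ consists of the chains in $\Nat\times[m]$, where $(i,a)<(j,b)$ means $i<j$ and $a\le b$. It is the increasing union of its full subcomplexes on $\{(i,a)\mid i<l\}\cup\{(l,m)\}$. Each is a finite cone with apex $(l,m)$. Hence $\R\Delta^m$ is contractible.
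\end{proof}

If $K$ is $\kappa_i$-small, then so are the three groupoids, and $\R K$ is equivalent to a type in $\U_i$.

\subsection{Kan complexes and types}

\begin{lemm}\label{lem:exact}
The functor $\R$ inverts weak equivalences and preserves pullbacks of Kan fibrations. The vertices of $K$ induce a bijection $\pi_0K\cong\|\R K\|_0$.
\end{lemm}
\begin{proof}
Horns are cones, so the induction used for cones above shows that their realisations are contractible. Trivial cofibrations are retracts of unions of sequences of pushouts of coproducts of horn inclusions. So $\R$ inverts them, and it inverts all weak equivalences by Ken Brown's lemma. The claim about $\pi_0$ follows by induction over skeleta, since both sides preserve the colimits involved and are singletons on simplices. In particular, a proposition about points of $\R K$ can be checked at vertices.

Call $K$ \emph{good} if, for every Kan fibration $E\to K$ and vertex $v$, the canonical map from $\R E_v$ to the fibre of $\R E\to\R K$ at $v$ is an equivalence. If $K$ and $L$ are good, then $\R$ preserves pullbacks of Kan fibrations along any map $L\to K$, by comparing fibres at vertices of $L$. So it suffices to show that every $K$ is good.

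A simplex is good, because $E_v\to E$ is then a weak equivalence. Coproducts of good objects are good. Suppose $K$ is the pushout of a span of good objects with one leg monic. Then $E$ is the pushout of its restrictions. After applying $\R$, both squares are pushouts and the map of spans is cartesian. By descent, the squares over the two coprojections are pullbacks. Every vertex of $K$ comes from one of the coprojections, so $K$ is good. The same argument applies to unions of sequences. Induction on dimension, followed by the union of the skeleta, finishes the proof.
\end{proof}

\begin{lemm}\label{lem:ff}
For Kan complexes $K$ and $L$, $\R$ induces a bijection from homotopy classes of maps $K\to L$ to $\|\R K\to\R L\|_0$. Surjectivity holds for every simplicial set $K$.
\end{lemm}
\begin{proof}
By Lemma~\ref{lem:exact}, evaluation gives a natural map $\R(L^M)\to(\R M\to\R L)$. It is an equivalence when $M$ is empty or a simplex. Both sides send the attachment of a simplex to a pullback, so it is an equivalence for finite $M$. Now take fibres of the Kan fibration $L^{\Delta^m}\to L^{\partial\Delta^m}$. We find that the Kan complex of fillers of $a:\partial\Delta^m\to L$ realises to the type of extensions of $\R a$ to $\R\Delta^m$. Hence every extension of $\R a$ is merely equal, as an extension, to the realisation of a filler.

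Let $M'\subseteq M$ be any simplicial sets, let $g:M'\to L$, and let $f:\R M\to\R L$ extend $\R g$. We claim that there merely is $h:M\to L$ extending $g$ with $\R h=f$. Let $M_d$ be the union of $M'$ and the simplices of dimension below $d$. Let $X_d$ be the type of extensions $h_d:M_d\to L$ of $g$ together with a path from $\R h_d$ to the restriction of $f$. The type $X_0$ is inhabited. The restriction $X_{d+1}\to X_d$ is surjective: use the previous paragraph and $\AC$ on the set of new simplices, and glue by the universal property of the pushout $\R M_{d+1}$. Dependent choice proves the claim, since $\R M$ is the colimit of the $\R M_d$.

The case $\emptyset\subseteq K$ is surjectivity. Since $\R$ inverts $K\times\Delta^1\to K$, it identifies homotopic maps, and the case $K\times\partial\Delta^1\subseteq K\times\Delta^1$ is injectivity.
\end{proof}

\begin{lemm}\label{lem:eso}
For $i\le N+1$, every $X:\U_i$ is merely equivalent to $\R K$ for a Kan complex $K$ in $V_i$.
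\end{lemm}
\begin{proof}
We build Kan complexes $\emptyset=K_0\subseteq K_1\subseteq\cdots$ in $V_i$ with compatible maps $f_d:\R K_d\to X$. Given $f_d$, consider the type of triples consisting of $m:\Nat$, a map $a:\partial\Delta^m\to K_d$, and an extension of $f_d\circ\R a$ to $\R\Delta^m$. Cover it by a set in $V_i$, attach one simplex for each element, and take a fibrant replacement $K_{d+1}$. The chosen extensions define $f_{d+1}$. Dependent choice gives a Kan complex $K=\bigcup_d K_d$ and a map $f:\R K\to X$.

By Lemma~\ref{lem:ff}, any map $\R\partial\Delta^m\to\R K$ is merely some $\R a$, and $a$ factors through some $K_d$. So every square from $\R\partial\Delta^m\to\R\Delta^m$ to $f$ merely has a diagonal filler. The type $\R\partial\Delta^m$ is the $(m-1)$-sphere, because $\partial\Delta^{m+1}$ is the union of a horn and a simplex along $\partial\Delta^m$. Thus the fibres of $f$ are merely inhabited, and all maps from spheres into them are merely constant. They are $k$-connected for every $k$, and $f$ is an equivalence by $\WP$.
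\end{proof}

\section{Uniqueness of interpretations}\label{sec:unique}

The composite $\R\sigma$ will preserve each type former up to equivalence. This does not give $\R\sigma\quo{A}\simeq A$ by a direct induction, because the equivalences would have to respect all definitional equalities. We compare the two sides by a logical relation that does respect them. This section is external.

\subsection{Logical functors}

\begin{parameter}
Let $\C$ be a small locally cartesian closed $\infty$-category with univalent morphisms $u_0,\dots,u_N$, each a pullback of the next. We assume that the pullbacks of $u_N$ include the identities and are closed under composition, diagonals and dependent products.
\end{parameter}

\begin{defn}[Logical functor]
A functor $F$ from the category of contexts of a model of $\T_N$ to $\C$ is \emph{logical} if the following hold.
\begin{description}
\item[(L1)] $F\emp$ is terminal, and $F$ sends the squares $\p\circ\gamma^+=\gamma\circ\p$ to pullbacks. For $A:\Ty_i\,\Gamma$, the map $F(\Gamma\ext A)\to F\Gamma$ is a pullback of $u_i$.
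\item[(L2)] $F$ inverts the reflexivity substitution $\Gamma\ext A\to\Gamma\ext A\ext A[\p]\ext\Id$. The image of application exhibits $F(\Gamma\ext\Pi\,A\,B)$ as the dependent product of $F(\Gamma\ext A\ext B)$ along $F\p$.
\item[(L3)] For $i<N$, $F$ sends $\emp\ext\U_i\ext\El\,\q\to\emp\ext\U_i$ to a morphism equivalent to $u_i$.
\end{description}
\end{defn}

\begin{thm}\label{thm:unique}
Let $F_1$ and $F_2$ be logical functors from $\Syn_N$ to $\C$. Their restrictions to $\Syn_n$ are naturally isomorphic as functors to the homotopy category of $\C$.
\end{thm}

The proof takes the rest of this section. Let $\J$ be the comma $\infty$-category with objects
\[
j=(c,\ \Gamma_1,\ \Gamma_2,\ x_1:c\to F_1\Gamma_1,\ x_2:c\to F_2\Gamma_2),
\]
where $c$ is in $\C$ and the $\Gamma_k$ are contexts of $\Syn_N$. It has the terminal object $(1,\emp,\emp)$. Present the presheaves on $\J$ by a model category $\E$ as in Section~\ref{sec:syntax}, with $\UU_0$ larger than $\J$. Its internal language contains copies of $\C$ and of the syntax, as follows.

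\subparagraph*{The copy of $\C$.}
The projection $\pi:\J\to\C$ has the right adjoint $c\mapsto(c,\emp,\emp)$. On each slice, $\pi:\J/j\to\C/c$ has the fully faithful right adjoint $d\mapsto(d,\Gamma_1,\Gamma_2)$. The presheaf over $j$ that $d$ represents in this way has sections
\begin{equation}\label{eq:sections}
j'\longmapsto\mathrm{Map}_{\C/c}(\pi j',d).
\end{equation}
These embeddings commute with base change and preserve finite limits. By \eqref{eq:sections} they also preserve dependent products. So $u_i$ gives a univalent universe $\bU_i$ in $\E$, and $\bU_N$ is closed under $\top$, $\Sigma$, $\Pi$ and identity types. A type is \emph{$\bU$-small} if it is equivalent to one in $\bU_N$.

\subparagraph*{The two copies of the syntax.}
For $k=1,2$, let $\Ty^k_i$, $\Tm^k$ and $\Sub^k\,\Gamma$ be the presheaves whose elements at $j$ are the types, the terms and the substitutions to $\Gamma$ in context $\Gamma_k$. They are presheaves of sets. So they are fibrant, all maps between them are fibrations, and paths in them are strict equalities. For $A:\Ty_i\,\Gamma_k$, the presheaf $\Tm^kA$ over $j$ is represented by the object $j.A$ obtained by replacing
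\[
\Gamma_k\ \text{ by }\ \Gamma_k\ext A\qquad\text{and}\qquad c\ \text{ by }\ c\times_{F_k\Gamma_k}F_k(\Gamma_k\ext A).
\]
Hence a function from $\Tm^kA$ to types or terms is a type or term in context $\Gamma_k\ext A$. The rules of $\T_N$ thus become higher-order operations on $\Ty^k$ and $\Tm^k$, and their equations hold strictly.

\subparagraph*{Dense maps.}
Call a type $Z$ \emph{negligible} if the constant-function map $X\to(Z\to X)$ is an equivalence for every $\bU$-small $X$ and for $X=\bU_N$. Call a map \emph{dense} if its fibres are negligible. Negligible types are closed under $\Sigma$, so dense maps are closed under composition as well as pullback. Families of $\bU$-small types extend uniquely along dense maps, and so do their sections. In particular, two dense maps from one type to $\bU$-small types differ by a unique equivalence.

\begin{lemm}\label{lem:dense}
For $k=1,2$ there are maps $\rho:\Ty^k_i\to\bU_i$ and $\eta:\Tm^kA\to\rho A$ with the following properties.
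\begin{enumerate}
\item $\eta$ is dense.
\item Given $B:\Tm^kA\to\Ty^k_i$ and $f:\Tm^k(\Pi\,A\,B)$, let $\bar B$ and $\bar f$ be the extensions of $\rho\circ B$ and $a\mapsto\eta\,(f\,a)$ along $\eta$. Then $f\mapsto\bar f$ is a dense map to $(x:\rho A)\to\bar B\,x$.
\item There are dense maps $\eta:\Tm^k(\Id\,a\,b)\to(\eta\,a=\eta\,b)$ that send $\refl$ to $\refl$.
\item For $i<N$, $\rho:\Ty_i^k\to\bU_i$ is dense.
\end{enumerate}
\end{lemm}
\begin{proof}
By (L1), $(j,A)\mapsto\pi(j.A\to j)$ is a functor into the pullbacks of $u_i$ and pullback squares. By (F2) it has a unique cocone to $u_i$. Transpose this cocone along the adjunction for $\pi$ and take the colimit over $(j,A)$. This gives a square from $\Tm^k\to\Ty^k_i$ to the universal family over $\bU_i$, and its two components are $\eta$ and $\rho$. At stage $j$, an element of $\rho A$ is a lift $x':c\to F_k(\Gamma_k\ext A)$ of $x_k$, and $\eta\,a$ is $F_k\langle a\rangle\circ x_k$.

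For (1), let $j'\to j$ be obtained by replacing $(\Gamma_k,x_k)$ by $(\Gamma_k\ext A,x')$ and keeping $c$. A map into $j'$ over $j$ is a term $a$ of the restriction of $A$, together with a path from $\eta\,a$ to the restriction of $x'$. So $j'$ represents the fibre of $\eta$ over $x'$. Since $\pi(j'\to j)$ is an identity, every presheaf of the form \eqref{eq:sections} has the same sections over $j'$ and over $j$. This holds at every stage, so the fibre is negligible.

For (2), at stage $j$ the family $B$ is a type in context $\Gamma_k\ext A$, and $f$ gives a term of it. Applying $F_k$ yields a family over $\rho A$ with a section. By (L1) they restrict along $\eta$ to $\rho\circ B$ and $a\mapsto\eta\,(f\,a)$, so they are $\bar B$ and $\bar f$. Thus (L2) identifies $f\mapsto\bar f$ with the map $\eta$ of the type $\Pi\,A\,B$, which is dense by (1).

In the same way, (L2) identifies $\rho(\Id\,a\,b)$ with $\eta\,a=\eta\,b$, compatibly with $\refl$. Finally, (L1) and (L3) identify $\eta:\Tm^k\,\U_i\to\rho\,\U_i$ with $\rho\circ\El$. This proves (3) and (4).
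\end{proof}

\subsection{The logical relation}

We now work in the internal language of $\E$.

\begin{defn}[Correspondence]
A \emph{correspondence} between $A_1:\Ty^1_i$ and $A_2:\Ty^2_i$ consists of
\begin{itemize}
\item a family ${\sim}:\Tm^1A_1\to\Tm^2A_2\to\UU_i$, whose elements we call \emph{witnesses};
\item a type $\bar A:\bU_N$ with dense maps $\eta_k:\Tm^kA_k\to\bar A$;
\item equivalences $(a_1\sim a_2)\simeq(\eta_1a_1=\eta_2a_2)$.
\end{itemize}
We write $A^*$ for the type of triples $a^*\equiv(a_1,a_2,w)$ with $w:a_1\sim a_2$. We write $\bar w$ for the path that corresponds to $w$, and $\bar a$ for $\eta_2a_2$.
\end{defn}

Each pair $(\bar A,\eta_k)$ is uniquely equivalent to $(\rho A_k,\eta)$, so Lemma~\ref{lem:dense} applies to it.

\begin{lemm}\label{lem:corr}\leavevmode
\begin{enumerate}
\item The type of correspondences between $A_1$ and $A_2$ is equivalent to $\rho A_1\simeq\rho A_2$.
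\item The map $a^*\mapsto\bar a$ from $A^*$ to $\bar A$ is dense.
\item Let $B_k:\Tm^kA_k\to\Ty^k_i$, with a correspondence between $B_1a_1$ and $B_2a_2$ for each $a^*:A^*$. Then there are a family $\bar B:\bar A\to\bU_N$ and dense maps $\eta_k:\Tm^k(B_ka_k)\to\bar B(\eta_ka_k)$ such that $b_1\sim_{a^*}b_2$ is equivalent to $\bar w_*(\eta_1b_1)=\eta_2b_2$.
\item If $\Tm^1(\mathsf{isProp}\,A_1)$ has an element, then every pair $a_1,a_2$ has a witness.
\end{enumerate}
\end{lemm}
\begin{proof}
For (1), the family $\sim$ with its equivalences ranges over a contractible type, by univalence of $\UU_i$. So does the pair $(\bar A,\eta_1)$. What remains is a dense map $\Tm^2A_2\to\rho A_1$, which amounts to an equivalence between $\rho A_2$ and $\rho A_1$.

The map in (2) is a pullback of $\eta_1$ followed by $\eta_2$.

For (3), extend $\rho\circ B_k$ along $\eta_k$ to a family $\bar B_k$ over $\bar A$. By (1) and transport along $\bar w$, the given correspondences amount to an element of $(a^*:A^*)\to\bar B_1\bar a\simeq\bar B_2\bar a$. By (2) it extends to $\bar A$, and it then identifies $\bar B_1$ with $\bar B_2$.

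For (4), Lemma~\ref{lem:dense}(3) gives $\eta_1a=\eta_1a'$ for all $a$ and $a'$. By density, $\bar A$ is a proposition.
\end{proof}

\begin{problem}\label{prob:glue}
Construct a displayed model over $\Syn_n$ in which types carry correspondences and terms carry witnesses.
\end{problem}
\begin{proof}[Construction]
The substitution calculus is that of gluing \cite{KHS}. Over a context $\Gamma$ we have a fibrant family on $\Sub^1\,\Gamma\times\Sub^2\,\Gamma$. Over a type $A$ we have a function that assigns to each element over $(\gamma_1,\gamma_2)$ a correspondence between $A[\gamma_1]$ and $A[\gamma_2]$. Over a term we have a function that assigns witnesses. Context extension is the dependent sum with $\sim$, and instantiation is composition. Every construction below is made once, with its parameters as variables, so it commutes strictly with instantiation. The first three steps are carried out at all levels up to $N$.

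\emph{Universes.} For $\U_i$, let $a_1\sim a_2$ be the type of correspondences between $\El\,a_1$ and $\El\,a_2$. It lies in $\UU_{i+1}$, and this definition gives the strict bijection required over $\El$. By Lemma~\ref{lem:corr}(1) it is equivalent to $\rho(\El\,a_1)=\rho(\El\,a_2)$ in $\bU_i$. Lemma~\ref{lem:dense}(4) completes it to a correspondence. For $\Lift$ we keep the given correspondence.

\emph{$\top$, $\Sigma$ and $\Pi$.} We use the trivial relation on $\top$, and
\begin{align*}
(a_1,b_1)\sim(a_2,b_2)&:\equiv(w:a_1\sim a_2)\times(b_1\sim_{(a_1,a_2,w)}b_2),\\
f_1\sim f_2&:\equiv(a^*:A^*)\to f_1a_1\sim_{a^*}f_2a_2 .
\end{align*}
The $\beta$ and $\eta$ laws hold strictly. Take $\bar B$ from Lemma~\ref{lem:corr}(3). The first relation is equivalent to equality of the images in $(x:\bar A)\times\bar B\,x$, and the maps to this type are dense. For the second, Lemma~\ref{lem:corr}(2) and function extensionality give
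\begin{equation}\label{eq:pi}
(f_1\sim f_2)\ \simeq\ \big((a^*:A^*)\to\bar f_1\,\bar a=\bar f_2\,\bar a\big)\ \simeq\ (\bar f_1=\bar f_2).
\end{equation}
The maps $f_k\mapsto\bar f_k$ are dense by Lemma~\ref{lem:dense}(2).

\emph{Identity types.} Fix $a^*\equiv(a_1,a_2,w)$. For $b^*\equiv(b_1,b_2,v)$ and $p_k:\Tm^k(\Id\,a_k\,b_k)$, the maps $p_1\mapsto\eta\,p_1\cdot\bar v$ and $p_2\mapsto\bar w\cdot\eta\,p_2$ are dense maps to the $\bU$-small type $\eta_1a_1=\eta_2b_2$. So they define a correspondence, with relation
\[
X\,(b^*,p_1,p_2):\equiv(\eta\,p_1\cdot\bar v=\bar w\cdot\eta\,p_2).
\]
The family $X$ has an element over $(a^*,\refl,\refl)$. Regard it as an algebra with one nullary constructor, and let $\sim$ be the family $\hat X$ of Lemma~\ref{lem:strict}. Its constructor $\refl^*$ is the witness for $\refl$.

The total type of $\hat X$ maps densely to $(b^*:A^*)\times(\eta_1a_1=\bar b)$. By Lemma~\ref{lem:corr}(2), this maps densely to the contractible type $(x:\bar A)\times(\eta_1a_1=x)$. So the total type is negligible. Given a displayed motive, the witnesses relating the two instances of the eliminator form a $\bU$-small family over it. Such a family is equivalent to a constant one, and evaluation of its sections at $\refl^*$ is an equivalence. The witness for the method therefore extends to a weak section. Lemma~\ref{lem:strict} makes it strict, which gives the eliminator and its computation rule.

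We record one consequence. When $b_k\equiv a_k$, the definition of $X$ shows that the witnesses of $\refl\sim\refl$ are equivalent to the paths $w=v$. Their sum over $v$ is thus contractible. So the map defined by path induction is an equivalence
\begin{equation}\label{eq:theta}
(w=v)\simeq(\refl\sim\refl),\qquad\refl\mapsto\refl^* .
\end{equation}

At this point, every expression built from universes, $\Lift$, $\top$, $\Sigma$, $\Pi$, identity types and their term formers has a displayed interpretation, once its parameters have one.

\emph{Inductive types and their constructors.} Consider an inductive type of level at most $n$, with related parameters. Its type $\Ind$ is an expression of the kind just described, so it carries a correspondence. It is a proposition in $\T_N$ by Parameter~\ref{par:N}. By Lemma~\ref{lem:corr}(4), the two elements of $\Ind$ given by the inductive type itself are related. The witness contains a correspondence between the two instances of the inductive type, say with relation $X$, and witnesses for all constructors.

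The witnesses for the point constructors make $X$ an algebra, indexed by pairs of terms. For a $\W$-type, a shape is a triple $(a^*,f_1,f_2)$ with output $(\mathsf{sup}\,a_1\,f_1,\mathsf{sup}\,a_2\,f_2)$. Its positions are the triples $b^*$ over $a^*$, with input $(f_1b_1,f_2b_2)$. For $\Nat$ there is one shape for zero and one unary shape for each pair of predecessors. For a pushout the shapes are the related arguments of $\mathsf{inl}$ and $\mathsf{inr}$, with no positions. For $\bot$ there are no shapes.

Let $\sim$ be the algebra $\hat X$ of Lemma~\ref{lem:strict}, with its constructors as witnesses. By univalence, $\hat X$ and $X$ are equal as correspondences equipped with these witnesses. For a pushout, we transport the witness for the path constructor along this equality.

\emph{Eliminators.} Given a displayed motive and witnesses for the methods, let $e_1$ and $e_2$ be the two instances of the eliminator. They compute strictly on point constructors, so
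\[
P\,(y_1,y_2,w):\equiv(e_1y_1\sim e_2y_2)
\]
is a displayed algebra over $\hat X$. The type $\Elim$ mentions only structure that has already been interpreted, and it is a proposition in $\T_N$. By Lemma~\ref{lem:corr}(4), its two elements given by $e_1$ and $e_2$ are related. In these elements the computation paths for point constructors are $\refl$. So by \eqref{eq:theta}, the witness consists of a weak section of $P$ and, for a pushout, a witness for the computation rule of the path constructor. Lemma~\ref{lem:strict} gives a path to a strict section, which we take as the displayed eliminator. We transport the remaining witness along that path.

\emph{Axioms.} Their types are propositions in $\T_N$, so Lemma~\ref{lem:corr}(4) gives witnesses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By initiality, the displayed model has a section. A closed type $A$ thus gets a closed correspondence. By Lemma~\ref{lem:corr}(1), evaluated at the terminal object of $\J$, this gives an equivalence $F_1(\emp\ext A)\simeq F_2(\emp\ext A)$. A substitution $\emp\ext A\to\emp\ext B$ gets a witness. The calculation \eqref{eq:pi} turns it into a homotopy between the two images of the substitution, modulo these equivalences. Finally, $\top$, $\Sigma$ and $\Lift$ make every context isomorphic to one of the form $\emp\ext A$.
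\end{proof}

\section{Self-interpretation and completeness}\label{sec:results}

For a context $\Theta$ of $\T$, let $\ISyn(\Theta)$ consist of the elements of the set-syntax of $\T_N$ in context $\Theta$, modulo provable equality. It is a model of $\T_N$, and quotation is the unique morphism $\Syn_N\to\ISyn(\emp)$. Let $\Kan$ be the category of Kan complexes in $V$. Sections~\ref{sec:syntax} and~\ref{sec:real} give functors
\[
\ISyn(\Theta)\xrightarrow{\ \sigma\ }\Kan(\Theta)\xrightarrow{\ \R\ }\C(\Theta).
\]
We equip $\C(\Theta)$ with the univalent morphisms $u_i$ given by $\U_0,\dots,\U_N$.

\begin{prop}\label{prop:logical}
The functor $\R\sigma$ is logical, for every $\Theta$.
\end{prop}
\begin{proof}
We first add witnesses in the style of Henkin. Since the syntax is countable, there is a sequence of contexts $\Theta=\Theta_0,\Theta_1,\dots$ with two properties. Each $\Theta_{l+1}$ is $\Theta_l\ext A$ for a type $A$ such that $\|A\|$ is provable in $\Theta_l$, and every such type is eventually added. Let $\Theta_\infty$ be the resulting infinite context. A term in it is a term in some $\Theta_l$. Every provable mere existence statement in $\Theta_\infty$ has a witness. A proposition over $\Theta$ that is provable in $\Theta_\infty$ is provable in $\Theta$, by eliminating finitely many truncations.

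Each of (L1)--(L3) says that a given map is an equivalence, that a given family is classified by a univalent universe, or that its classifying map is an equivalence. These are propositions of $\T$. So it suffices to check them in $\C(\Theta_\infty)$.

The category $\Kan(\Theta_\infty)$, with the provable Kan fibrations, is a $\pi$-tribe. This is because ZFC proves the axioms for Kan complexes, and the factorisations and liftings that they assert have witnesses. For the same reason, Lemmas~\ref{lem:ff} and~\ref{lem:eso} show that $\R$ induces an equivalence between the homotopy categories of $\Kan(\Theta_\infty)$ and $\C(\Theta_\infty)$. By Lemma~\ref{lem:exact} and (F3), $\R$ identifies the localisation of $\Kan(\Theta_\infty)$ with $\C(\Theta_\infty)$.

By Problem~\ref{prob:sset} and (F1), $\sigma$ is a logical functor into this localisation, relative to the universal $\kappa_i$-small Kan fibrations. It remains to identify their realisations with the $u_i$. By (F2) it suffices to compare the classes of their pullbacks. The following conditions on a Kan fibration $E\to K$ are equivalent.
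\begin{enumerate}
\item It is fibrewise equivalent to a $\kappa_i$-small Kan fibration.
\item Each fibre $E_v$ over a vertex is equivalent to a $\kappa_i$-small Kan complex.
\item Each $\R E_v$ is equivalent to a type in $\U_i$.
\item Each fibre of $\R E\to\R K$ is equivalent to a type in $\U_i$.
\end{enumerate}
The first two are equivalent by passing to a minimal fibration. The second and third are equivalent by Lemmas~\ref{lem:ff} and~\ref{lem:eso}, and the last two by Lemma~\ref{lem:exact}.
\end{proof}

\begin{problem}[Self-interpreter]\label{prob:interp}
In $\T$, define functions on the set-syntax of $\T_n$
\begin{align*}
\sem{-}&:\Con\to\U_n, & \sem{-}&:\Ty_i\,\Gamma\to\sem{\Gamma}\to\U_i,\\
\sem{-}&:\Sub\,\Delta\,\Gamma\to\sem{\Delta}\to\sem{\Gamma}, & \sem{-}&:\Tm\,\Gamma\,A\to(x:\sem{\Gamma})\to\sem{A}\,x .
\end{align*}
For all elements of the set-syntax, they should preserve identities, composition and instantiation up to paths, and the context and type formers up to equivalence:
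\begin{align*}
\sem{\emp}&\simeq\top, & \sem{\Gamma\ext A}&\simeq(x:\sem{\Gamma})\times\sem{A}\,x,\\
\sem{\U_i}\,x&\simeq\U_i, & \sem{\Pi\,A\,B}\,x&\simeq(a:\sem{A}\,x)\to\sem{B}\,(x,a),\\
\sem{\Nat}\,x&\simeq\Nat, & \sem{\Id\,a\,b}\,x&\simeq(\sem{a}\,x=\sem{b}\,x),
\end{align*}
and likewise for $\El$, $\Lift$, $\top$, $\Sigma$, $\bot$, $\W$ and pushouts.
\end{problem}
\begin{proof}[Construction]
Map the set-syntax of $\T_n$ to that of $\T_N$. Put $\sem{\Gamma}:\equiv\R\sigma\Gamma$ and $\sem{\gamma}:\equiv\R\sigma\gamma$. Let $\sem{A}\,x$ be the fibre of $\sem{\p}$ over $x$, and let $\sem{a}$ be the section given by $\sem{\langle a\rangle}$.

To prove a law, apply Proposition~\ref{prop:logical} with $\Theta$ the context of its variables, for example $\Gamma:\Con$, $A:\Ty_i\,\Gamma$, $B:\Ty_i\,(\Gamma\ext A)$. By (L1), $\sem{A}\,x$ is equivalent to a type in $\U_i$. By induction on the length of $\Gamma$, $\sem{\Gamma}$ is equivalent to a type in $\U_n$. Such a type with its equivalence is unique by univalence, so we may pass to it.

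Functoriality and (L1) give the laws of the substitution calculus. The laws for $\top$, $\Sigma$ and $\Lift$ come from isomorphisms of contexts. Those for $\Pi$ and $\Id$ are (L2), and those for $\U_i$ and $\El$ follow from (L3) and (L1). Homotopy-initiality of an inductive type is provable in $\T_N$ and is expressed by the type formers just treated. So the interpretation of an inductive type is homotopy-initial for the interpreted parameters, and is therefore equivalent to the corresponding inductive type.
\end{proof}

We read a context $\Gamma$ of $\Syn_n$ as a closed type of $\T$ by taking iterated $\Sigma$-types, and a substitution as a function.

\begin{thm}[Adequacy]\label{thm:adequacy}
For every context $\Gamma$ of $\Syn_n$ there is a closed term $e_\Gamma:\sem{\quo{\Gamma}}\simeq\Gamma$ of $\T$, such that $\T$ proves
\[
e_\Gamma\circ\sem{\quo{\gamma}}=\gamma\circ e_\Delta
\]
for every substitution $\gamma:\Sub\,\Delta\,\Gamma$. In particular, for every closed type $A$ there is an equivalence $\sem{\quo{A}}\simeq A$, and it sends $\sem{\quo{a}}$ to $a$ for every closed term $a:A$.
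\end{thm}
\begin{proof}
Let $F_1:\Syn_N\to\C(\emp)$ send each context to itself. It is logical by (F1). Let $F_2$ be $\R\sigma\quo{-}$, which is logical by Proposition~\ref{prop:logical}. Apply Theorem~\ref{thm:unique}. By (F1), morphisms in the homotopy category of $\C(\emp)$ are closed functions modulo provable equality. For the last sentence, take $\Gamma=\emp\ext A$ and $\gamma=\langle a\rangle$.
\end{proof}

For a closed type $A$ of $\T_n$, let $\mathrm{Val}_N(A)$ be the following sentence of set theory: for all inaccessible cardinals $\kappa_0<\dots<\kappa_N$, the Kan complex $\sigma(\emp\ext A)$ is nonempty. Since $C$ is contractible, this says that $A$ has an element in the simplicial model over any vertex of $C$.

\begin{thm}[Completeness]\label{thm:complete}
For every closed type $A$ of $\T$, the following are equivalent.
\begin{enumerate}
\item $\T$ proves $\|A\|$.
\item ZFC proves $\mathrm{Val}_N(A)$ for all sufficiently large $N$.
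\end{enumerate}
\end{thm}
\begin{proof}
Assume (1). The derivation lies in $\T_N$ for all large $N$. ZFC checks the derivation and carries out Problem~\ref{prob:sset}, so it proves that the interpretation of $\|A\|$ is nonempty. If the interpretation of $A$ were empty, then that of $\|A\|$ would map to the empty type. This proves (2).

Assume (2). Choose $n$ such that $A$ lies in $\T_n$, and choose $N$ large enough for both (2) and Parameter~\ref{par:N}. By Lemma~\ref{lem:choice}(3), $\T$ proves that $\mathrm{Val}_N(A)$ holds in $V$. Instantiating it at $\kappa_0,\dots,\kappa_N$ shows that $\sigma\quo{\emp\ext A}$ merely has a vertex. So its realisation is merely inhabited, and by Theorem~\ref{thm:adequacy} so is $A$.
\end{proof}

Both $\AC$ and $\WP$ hold in the simplicial model. Hence any extension of HoTT that is complete in this sense must prove them.

We end with three applications. The first removes the truncation from the set interpretation of \cite{AKX}. We omit their constants $\mathsf{inU}$ and $\mathsf{inEl}$, since interpreting $\mathsf{inU}$ as the identity would make $X$ a retract of a set.

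\begin{cor}
In $\T$, for arbitrary $X:\U_i$ and $Y:X\to\U_i$, the set-syntax with $\Pi$-types and a base family has an interpretation in $\U_i$, in the sense of Problem~\ref{prob:interp}, that sends the base family to $(X,Y)$.
\end{cor}
\begin{proof}
Take $n=i+1$, and let $\Xi$ be the context of the set-syntax of $\T_n$ that declares a type in $\U_i$ and a family over it. The telescopes of level $i$ over $\Xi$ form a set-level model of the smaller theory, so they receive a morphism from its set-syntax. By Problem~\ref{prob:interp}, $(X,Y)$ determines a point of $\sem{\Xi}$. Apply $\sem{-}$ and take fibres over this point.
\end{proof}

\begin{cor}\label{cor:towers}
Let $A_0,A_1,\dots$ be closed types of level $i$ in $\T_n$, given by a computable sequence of derivations. There is a closed term $F:\Nat\to\U_i$ of $\T$ with $F\,k\simeq A_k$ for every numeral $k$. A computable sequence of maps $A_{k+1}\to A_k$ in $\T_n$ is likewise represented by a term of $(k:\Nat)\to F\,(k+1)\to F\,k$.
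\end{cor}
\begin{proof}
By excluded middle, decide whether the program halts on $k$ with a derivation of a closed type of level $i$. If it does, let $F\,k$ be the interpretation of that type, and otherwise let it be $\bot$. For each numeral, $\T$ verifies the computation, and Theorem~\ref{thm:adequacy} applies. For maps, put $F\,k:\equiv\bot$ unless all the types and maps up to index $k$ are produced and fit together.
\end{proof}

For example, the types of $k$-truncated semisimplicial types form such a tower \cite{eat,2LTT}. So does any other tower of coherence conditions that a program can print using a bounded number of universes.

\begin{cor}\label{cor:2ltt}
Consider two-level type theory \cite{2LTT} with inner theory $\T$, equality reflection in the outer theory, and the axiom that the inner and outer natural numbers are isomorphic. If it has a closed term of a closed type $A$ of $\T$, then $\T$ proves $\|A\|$.
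\end{cor}
\begin{proof}
For large $N$, ZFC interprets the derivation in the model of Problem~\ref{prob:sset} over a vertex of $C$. The outer universes are the $\VV_i$, and both types of natural numbers are the discrete simplicial set $\Nat$. So ZFC proves $\mathrm{Val}_N(A)$, and Theorem~\ref{thm:complete} applies.
\end{proof}

\section{Conclusions}\label{sec:conclusion}

With choice and Whitehead's principle, the ordinary set-syntax of HoTT has a standard interpretation in untruncated types, and HoTT proves exactly the propositions that set theory proves about its simplicial model. The syntax needs no added coherence laws. The interpreter factors through strict groupoids, where coherence is finite, and a logical relation shows that the result is the intended one.

The axioms are used in an essential way. Our interpreter does not compute, and it only produces realisations of simplicial sets, so this construction cannot be adequate in a theory that allows other types. We do not determine which weaker axioms suffice for self-interpretation by other means.

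Theorem~\ref{thm:unique} uses nothing about the axioms except that they are propositions. It could therefore be applied with other set-level models in place of simplicial sets. It would be interesting to obtain in this way complete axiomatisations of other $\infty$-toposes, such as simplicial spaces or parametrised spectra.

\end{document}
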